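# Universality of the gamma and tail processes for discrete β-ensembles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borodin and Olshanski conjectured that the gamma kernel and the tail kernel describe discrete orthogonal polynomial ensembles near a point where the particle density jumps from 1 to 0, on the lattice scale and on intermediate scales respectively. We prove a precise form of this conjecture in both regimes, for discrete β-ensembles with every β > 0. We assume a local condition on the weight and conditions on the height function at a single scale. On the lattice scale the latter are necessary as well as sufficient. The theorem applies to a large class of explicit potentials and to the zw-measures with any Jack parameter. For rational β, the intermediate limit retains only two real numbers from the fine structure of the weight. The proofs use no correlation kernels and rest on a contraction property of Kerov's growth process.

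**Contents**

0. Introduction
1. The z-measures and the growth process
2. The contraction property
3. The gamma process
4. The tail process
5. The factorization property
6. Universality
7. Confining potentials and zw-measures
8. Changing the weight near the junction

## 0. Introduction

The local statistics of a discrete log-gas depend on the shape of its macroscopic density. For β = 2, a point where the density lies strictly between 0 and 1 produces the discrete sine kernel, and a regular edge produces the Airy kernel [BKMM]. This paper treats a *junction*, a point with a fully packed region on one side and an empty region on the other.

**The conjecture.** Borodin and Olshanski [BO1] studied three exactly solvable families with a junction. On the lattice scale all three gave the same limit, the gamma kernel. For the z-measures they obtained the tail kernel on intermediate scales, and for the zw-measures they left this regime open (Problem 7.6). They conjectured that both kernels are universal for discrete orthogonal polynomial ensembles at a junction. We know of no published proof of either half.

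**Discrete β-ensembles.** Let β = 2θ. Following [BGG1], consider $N$ particles $\ell_1>\dots>\ell_N$ with gaps in $\theta+\mathbb Z_{\ge0}$ and with law proportional to

$$\Delta(\ell)\prod_i\omega_N(\ell_i),\qquad \Delta(\ell)=\prod_{i<j}\frac{\Gamma(\ell_i-\ell_j+1)\,\Gamma(\ell_i-\ell_j+\theta)}{\Gamma(\ell_i-\ell_j)\,\Gamma(\ell_i-\ell_j+1-\theta)}.\tag{0.1}$$

For θ = 1 this is the orthogonal polynomial ensemble with weight $\omega_N$. We put the junction at the origin, with the packed region on the left. Particles to its right and holes to its left are called *defects*.

**The two limit processes.** In §§3–4 we construct the two candidate limits for every θ > 0, starting from the z-measures with Jack parameter. The *gamma process* is a random configuration with infinitely many defects. The *tail process* is a dilation invariant point process on $\mathbb R\setminus\{0\}$. For θ = 1 they are the determinantal processes of [BO1].

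**The universality theorem.** The main result is Theorem 6.1. Suppose that, on a window of length $L\to\infty$, the ratio $\omega_N(x+1)/\omega_N(x)$ is close to an arbitrary constant times $(x+z)(x+z')/(x+\theta N)^2$. Suppose also that the height function has bounded mean oscillation at the scale $L$. Let $n_N$ be the total distance from the origin of the defects in the window.

If $n_N\to\infty$, the ensemble converges to the gamma process. At every scale $R$ with $1\ll R\ll n_N$, its defects converge to the tail process. Nothing is assumed about the weight outside the window. Given the local form of the weight, the conditions for the gamma limit are also necessary.

In §7 we deduce statements whose hypotheses concern the weight alone. They include the zw-measures for all θ. For θ = 1 this settles Problem 7.6 of [BO1] at the level of point processes, in the whole range $1\ll R\ll N$.

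**Changing the weight near the junction.** For rational θ, we may replace $(x+z)(x+z')$ by any positive function of the form $x^2+sx+O(1)$ (Theorem 8.1). This alters the lattice limit, but the intermediate limit is still a tail process. For the corresponding measures on partitions of $n$, the longest rows and columns also have the same limit as under a z-measure. The z-measures thus play the role that the Ewens measures play among logarithmic combinatorial structures [ABT], a comparison suggested in [BO1].

**The method.** The z-measures are the marginals of a growth process introduced by Kerov [K1]. We show that two copies of this process can be coupled so that a weighted area between them is a supermartingale. The process therefore forgets its past near the diagonal. An approximate conservation law carries this loss of memory to intermediate scales, and the three regimes become asymptotically independent. Finally, after a suitable conditioning, a general ensemble is a z-measure multiplied by a bounded density that sees only the largest scale.

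**Comparison with earlier work.** For general β, global fluctuations of (0.1) are studied in [BGG1], [BGG2], and soft edges in [GH]. Pfaffian formulas for the z-measures exist when θ = 2 or 1/2 [S]. For integer θ, tail asymptotics of the limiting measures on the Thoma simplex were computed in [BO2, §6].

The coupling in §2 is the basic coupling of attractive particle systems [L]. Following a Cauchy transform along characteristics, as in §4, goes back to [K2] and is standard for Dyson Brownian motion [HL]. Lemma 5.3 is a uniform version of a special case of Olshanski's support theorem [O2].

We prove convergence of point processes, not of kernels. We give no formulas for the higher correlation functions when θ ≠ 1, and we do not treat the ensembles of [BO1, §8].

## 1. The z-measures and the growth process

Fix θ > 0, and let Λ be the closure of $\mathbb Z+\theta\mathbb Z$. Thus $\Lambda=b^{-1}\mathbb Z$ if θ is rational with denominator $b$, and $\Lambda=\mathbb R$ otherwise. We fix a pair $(z,z')$ that is *admissible*, meaning that

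$$g(x)=(x+z)(x+z')>0\quad\text{on }\Lambda .$$

Then $g(x)\asymp1+x^2$ on Λ. The positive constants $C$ and $c_0$ may change from line to line and may depend on quantities that are held fixed.

A *shifted diagram* is a pair $\gamma=(\tau,\lambda)$, where $\tau\in\Lambda$ and λ is a Young diagram. The box $(i,j)$ has *content* $c=\tau+(j-1)-\theta(i-1)$. The *particles* and *holes* of γ are

$$\ell_i=\tau+\lambda_i-\theta(i-1),\qquad h_j=\tau+(j-1)-\theta\lambda'_j .$$

The intervals $[\ell_i-\theta,\ell_i]$ and $[h_j,h_j+1]$ tile the line. Let $O$ be the union of the former, and put

$$\rho=\mathbf 1_O-\mathbf 1_{(-\infty,0)},\qquad \nu(dx)=|\rho(x)|\,dx,\qquad V(\gamma)=\int\frac{\nu(dx)}{(1+|x|)^{1/4}} .$$

Note that $\rho(x)$ has the sign of $x$ wherever it is nonzero.

Adding a box of content $c$ moves a particle from $c$ to $c+1$ and a hole from $c$ to $c-\theta$. It changes ρ by $-\eta_c'$, where $\eta_c=\mathbf 1_{[c,c+1]}*\mathbf 1_{[-\theta,0]}$. The function $\eta_c$ is nonnegative, is supported by $[c-\theta,c+1]$, and has integral θ. Hence

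$$\int\rho\,dx=\tau,\qquad \int|x|\,\nu(dx)=\theta|\lambda|+\tau^2/2.\tag{1.1}$$

For $\operatorname{Im}u>0$ set

$$f(u)=\exp\int\frac{\rho(x)\,dx}{u-x}=u\sum_c\frac{p(c)}{u-c},\qquad p(c)=\exp\Big(-\int\frac{|\mathbf 1_O(x)-\mathbf 1_{x<c}|}{|x-c|}\,dx\Big).\tag{1.2}$$

The sum runs over the contents of the addable boxes, and it is the partial fraction expansion of $f(u)/u$. The numbers $p(c)$ form Kerov's *transition measure*. By (1.1), it is a probability measure with mean τ and variance $\theta|\lambda|$.

Write $a$ and $l$ for the arm and leg lengths of a box. The *z-measure* on partitions of $n$ is

$$M^{(n)}_\tau(\lambda)=\frac{n!}{(t)_n}\,W(\lambda)\prod_{\square\in\lambda}g(c),\qquad W(\lambda)=\prod_{\square\in\lambda}\frac1{(a+\theta l+1)(a+\theta l+\theta)},\qquad t=\frac{g(\tau)}\theta .$$

In the usual notation its parameters are $z+\tau$, $z'+\tau$, θ. We need two known facts, see [K1], [BO2], [GH, §6].

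First, for diagrams with at most $k$ rows and with $y=\tau-k\theta$,

$$W(\lambda)=\mathrm{const}\cdot\frac{\Delta(\ell_1,\dots,\ell_k)}{\prod_{i\le k}\Gamma(\ell_i-y)\,\Gamma(\ell_i-y+1-\theta)} .\tag{1.3}$$

Second, consider the *growth process*, which adds each addable box at rate $g(c)p(c)$. In a state with $n$ boxes its total rate is $r_n=g(\tau)+\theta n$. Let $\gamma^{(n)}$ be its state when it has $n$ boxes. If it starts from $(\tau,\varnothing)$, then $\gamma^{(n)}$ has law $M^{(n)}_\tau$.

We write $\gamma_s$ for the state at time $s$, $\mathcal L$ for the generator, and $T_s$ for the semigroup.

**Proposition 1.1.** *We have $\mathcal LV\le C-c_0\sum p(c)|c|^{3/4}$. For every σ > 0, the expectations of $e^{\sigma V(\gamma_s)}$ and $e^{\sigma V(\gamma^{(n)})}$ are bounded, uniformly in $s$ and $n$, in terms of σ and the initial value of $V$.*

*Proof.* We have $V=\int v\rho$ with $v(x)=\operatorname{sgn}(x)(1+|x|)^{-1/4}$. Adding a box changes $V$ by a bounded amount $\delta_c$. For $|c|>1+\theta$ we have $\delta_c=\int v'\eta_c\asymp-|c|^{-5/4}$. This gives the first claim, and also $\sum g\,p\,\delta_c^2\le C$.

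For $y>0$, (1.2) and Jensen's inequality give

$$\int\frac{|x|\,\nu(dx)}{x^2+y^2}=-\log|f(iy)|\le-\log\sum p(c)\frac{y^2}{c^2+y^2}\le\sum p(c)\log\Big(1+\frac{c^2}{y^2}\Big).$$

Integrating against $y^{-1/4}dy$ yields $V\le C\sum p(c)|c|^{3/4}$. Therefore

$$\mathcal Le^{\sigma V}\le e^{\sigma V}(C_\sigma-c_0\sigma V)\le C'_\sigma-e^{\sigma V}.$$

This proves the bound in continuous time. The numbers $e_n=\mathbb E\,e^{\sigma V(\gamma^{(n)})}$ satisfy $e_{n+1}\le e_n+(C'_\sigma-e_n)/r_n$, so they are bounded too. ∎

## 2. The contraction property

We view a shifted diagram as the down-set $\lambda\cup\{i\le0\}\cup\{j\le0\}$ in $\mathbb Z^2$. It may be translated together with its content function. Two shifted diagrams $\gamma,\tilde\gamma$ are *aligned* if they are placed in $\mathbb Z^2$ with the same content function. Their union and intersection are then shifted diagrams as well.

Their symmetric difference consists of finitely many boxes and half-infinite rows and columns. So the distance

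$$D(\gamma,\tilde\gamma)=\sum_{\square\in\gamma\triangle\tilde\gamma}\frac1{g(c)}$$

is finite. Put $Y=\sum_{\tilde\gamma\setminus\gamma}\eta_c-\sum_{\gamma\setminus\tilde\gamma}\eta_c$, so that $Y'=\rho-\tilde\rho$.

Two boxes that are incomparable in the product order have contents at least $1+\theta$ apart. Hence the two sums defining $Y$ do not overlap, and

$$D\asymp\int\frac{|Y(x)|\,dx}{1+x^2},\qquad \log\frac{\tilde f(u)}{f(u)}=\int\frac{Y(x)\,dx}{(u-x)^2},\tag{2.1}$$

$$|Y(x)-Y(0)|\le(V+\tilde V)(1+|x|)^{1/4}.\tag{2.2}$$

**Lemma 2.1.** *If $\gamma\subset\tilde\gamma$ and a box of content $c$ is addable to both, then $p(c)\le\tilde p(c)$.*

*Proof.* Every box of $\tilde\gamma\setminus\gamma$ is incomparable with the given box. So $Y\ge0$, and $Y$ vanishes near $c$. Let $u\to c$ in (2.1). ∎

We couple two aligned growth processes as follows. A box addable to both is added simultaneously at the smaller of its two rates. All remaining additions are made separately.

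**Proposition 2.2.** *Under this coupling $\mathcal LD\le0$. If the rates of one process are multiplied by factors $1+O(\varepsilon)$, then $\mathcal LD\le C\varepsilon$.*

*Proof.* Give each box the mass $1/g(c)$. The growth process gains mass at rate $\sum p(c)=1$ in every state. The distance $D$ is the mass of $\gamma\cup\tilde\gamma$ in excess of $\gamma\cap\tilde\gamma$.

A box joins the union at the larger of its two rates, a rate being zero where the box is not addable. By Lemma 2.1 this is at most its rate in the diagram $\gamma\cup\tilde\gamma$. So the union gains mass at rate at most 1.

A box addable to the intersection is addable to each of $\gamma,\tilde\gamma$ that does not contain it. By Lemma 2.1 it joins the intersection at least at its rate in the diagram $\gamma\cap\tilde\gamma$. So the intersection gains mass at rate at least 1.

With perturbed rates, both bounds change by $O(\varepsilon)$. ∎

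A *test function* is a bounded Lipschitz function $F$ of finitely many values $\log f(u_1),\dots,\log f(u_k)$. By (2.1),

$$|F(\gamma)-F(\tilde\gamma)|\le C\min(1,D).\tag{2.3}$$

**Proposition 2.3.** *For every test function $F$ and every $K$, we have $T_sF(\gamma)-T_sF(\tilde\gamma)\to0$ as $s\to\infty$, uniformly over aligned pairs with $D,V,\tilde V\le K$.*

*Proof.* Let $\Psi=1-e^{-D}$. The jumps of $D$ are bounded, so Proposition 2.2 gives

$$\mathcal L\Psi\le-c_0e^{-D}\sum(\text{rate})\cdot(\text{jump of }D)^2 .$$

Fix $\delta,K'>0$. We claim that $\mathcal L\Psi$ is bounded above by a negative constant on the set $\mathcal S=\{\delta\le D\le K',\ V,\tilde V\le K'\}$.

If $\gamma\triangle\tilde\gamma$ has no box with $|c|\le R$, where $R$ is large, then (2.1) and (2.2) give $D\le CR^{-3/4}$. So on $\mathcal S$ there is a box of bounded content in, say, $\tilde\gamma\setminus\gamma$.

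Starting from this box, walk through boxes outside γ. Step left when the content is positive and up otherwise, so that the content stays bounded. Once the prescribed step would enter γ, use only the other step, until an addable box of γ is reached. This last stretch runs along consecutive particles on the positive half-line or consecutive holes on the negative half-line. Its length is bounded because $V\le K'$.

We have found a box of bounded content $c$ that is addable to γ and belongs to $\tilde\gamma$. The integrand defining $p(c)$ in (1.2) vanishes on $(c-\theta,c+1)$, so $-\log p(c)\le C(1+V)$. Thus this box is added at a rate bounded below, and its addition changes $D$ by $-1/g(c)$. The claim follows.

The expected total time spent in $\mathcal S$ is therefore bounded. By Propositions 1.1 and 2.2, we can choose $K'$ so that at each time $\max(D,V,\tilde V)>K'$ has probability at most δ. Hence $\mathbb E\Psi\le3\delta$ at some time that is bounded in terms of δ and $K$. Since $\mathbb E\Psi$ is nonincreasing, (2.3) finishes the proof. ∎

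## 3. The gamma process

We identify a shifted diagram with its set of particles. Let $\mathcal X_K$ be the space of subsets of Λ that have consecutive gaps in $\theta+\mathbb Z_{\ge0}$ and satisfy $V\le K$, with the vague topology. It is compact. The functions $\log f(u)$ are continuous on it and separate its points.

In integrals over Λ, the symbol $dx$ denotes Lebesgue measure if $\Lambda=\mathbb R$, and $b^{-1}$ times counting measure otherwise. Put

$$\kappa=\Big(\int_\Lambda\frac{dx}{g(x)}\Big)^{-1}.$$

**Theorem 3.1.** *There is a probability measure $P^{\rm gamma}$ on $\bigcup_K\mathcal X_K$, with expectation $\langle\cdot\rangle$, such that $T_sF(\gamma)\to\langle F\rangle$ as $s\to\infty$ for every test function $F$. The convergence is uniform over shifted diagrams with $V(\gamma)\le K$. Moreover,*

$$\langle f(u)\rangle=u\int_\Lambda\frac{\kappa\,dx}{g(x)(u-x)} .\tag{3.1}$$

*Proof.* All limits below are uniform over $V(\gamma)\le K$. Put $\bar T_S=S^{-1}\int_0^ST_s\,ds$.

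(a) The diagrams γ and $\gamma_{s'}$ are aligned, and $\mathbb ED(\gamma,\gamma_{s'})=s'$. By Propositions 1.1 and 2.3, for each fixed $S$,

$$T_sF(\gamma)-T_s\bar T_SF(\gamma)\to0\qquad(s\to\infty).$$

(b) Let $m_S$ be the expected transition measure of $\gamma_s$, averaged over $s\in[0,S]$. By the first claim of Proposition 1.1, the measures $m_S$ with $S\ge1$ are tight.

Let ψ be continuous with compact support. The functions $\sum\psi(\ell_i)$ and $\sum\psi(h_j)$ are bounded. Applying Dynkin's formula to them gives

$$\int\big(\psi(x+1)-\psi(x)\big)g\,dm_S=O(1/S),\qquad\int\big(\psi(x-\theta)-\psi(x)\big)g\,dm_S=O(1/S).$$

So for every limit point $m$, the measure $gm$ is invariant under translation by 1 and by θ. It is therefore a Haar measure on Λ, and $m_S\to\kappa\,dx/g$.

(c) We show that $\bar T_SF(\gamma)-\bar T_SF(\tilde\gamma)\to0$ as $S\to\infty$, for any $\gamma,\tilde\gamma$ with $V,\tilde V\le K$.

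Run the process from γ for a uniform random time in $[0,S]$, obtaining a diagram α. Mark an addable box of α according to the transition measure, and let $x$ be its content. Define $\tilde\alpha$ and $\tilde x$ from $\tilde\gamma$ in the same way. By (b), the two experiments can be coupled so that $x-\tilde x\to0$ in probability.

Let $\hat\alpha$ be $\tilde\alpha$ with all contents increased by $x-\tilde x$. Align α and $\hat\alpha$ by superposing the marked boxes. Then $Y(x)=0$, so $D(\alpha,\hat\alpha)$ is tight by (2.1) and (2.2). Given δ, Proposition 2.3 provides a time $s$, independent of $S$, with

$$\mathbb E|T_sF(\alpha)-T_sF(\hat\alpha)|\le\delta\qquad\text{for all large }S.$$

Shifting all contents by a small ε multiplies the rates by $1+O(\varepsilon)$ and changes $F$ by $O(\varepsilon)$. By Proposition 2.2,

$$|T_sF(\hat\alpha)-T_sF(\tilde\alpha)|\le C(1+s)|x-\tilde x| .$$

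Finally $\bar T_ST_sF-\bar T_SF=O(s/S)$, which proves (c).

(d) By (c) and Proposition 1.1, for large $S$ the quantity $T_s\bar T_SF(\gamma)$ is within δ of a number that depends on neither $s$ nor γ. By (a), $T_sF(\gamma)$ converges to a constant. Tightness of $V$ now gives the measure $P^{\rm gamma}$. Since $f(u)$ is bounded, (b) gives (3.1). ∎

From now on, unless stated otherwise, the process starts from $(\tau,\varnothing)$, where τ may vary but stays bounded.

**Corollary 3.2.** *Let $F$ be bounded, and continuous on each $\mathcal X_K$. If $n\to\infty$ and $m/n\to0$, then $\mathbb E[F(\gamma^{(n)})\mid\gamma^{(m)}]\to\langle F\rangle$ in $L^1$.*

*Proof.* By Proposition 1.1 and the Stone–Weierstrass theorem, we may assume that $F$ is a test function. Fix $S$ and put $n'=\lfloor e^{-\theta S}n\rfloor$.

The time needed to grow from $n'$ to $n$ boxes is a sum of independent exponential variables with rates $r_k$. It tends to $S$ in probability. By (2.3), the expected variation of $F$ during a time interval of length ε is $O(\varepsilon)$. Hence

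$$\mathbb E[F(\gamma^{(n)})\mid\gamma^{(n')}]=T_SF(\gamma^{(n')})+o(1).$$

Now let $S\to\infty$, using Theorem 3.1 and the tightness of $V(\gamma^{(n')})$. ∎

In particular $M^{(n)}_\tau\to P^{\rm gamma}$. The z-measures $M_{z,z',\xi}$ of [BO1] are mixtures of the $M^{(n)}_0$ in which $n\to\infty$ as $\xi\nearrow1$. So for θ = 1 our measure is the gamma kernel process, after the shift $x=\ell-\tfrac12$.

## 4. The tail process

Put

$$q(u)=u\log f(u),\qquad\text{so that}\qquad-\operatorname{Im}q(u)=\int\frac{\operatorname{Im}u}{|u-x|^2}\,|x|\,\nu(dx).\tag{4.1}$$

Write $q_n$ for this function evaluated on $\gamma^{(n)}$. The next proposition says that growth acts on $q$ almost as a dilation.

**Proposition 4.1.** *Let ζ range over a compact subset of the upper half-plane, and let $d\ge2$. Start the process from any shifted diagram with $V\le K$. For $m\le n$ and $1\le R\le r_m$,*

$$\big\|q_n(\zeta R\,r_n/r_m)-q_m(\zeta R)\big\|_{L^d}\le CR^{-3/8}.$$

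*If the initial diagram is $(\tau,\varnothing)$, then also $\|q_n(\zeta R)\|_{L^d}\le C$ for $1\le R\le r_n$.*

*Proof.* We only use points $u\in\zeta\cdot[1,\infty)$. For these, $|u-x|\asymp|u|+|x|$ for all real $x$. From (1.2),

$$|f|\le C,\qquad|\log f|+|u(\log f)'|+|u^2(\log f)''|\le C|u|^{-3/4}V.\tag{4.2}$$

Consequently

$$\sum p(c)\frac{1+c^2}{|u-c|^2}\le C|u|^{-2}+C\big(1-\operatorname{Re}f(i|u|)\big)\le C|u|^{-3/4}(1+V).\tag{4.3}$$

Adding a box changes $q(u)$ by

$$u\int\frac{\eta_c(x)\,dx}{(u-x)^2}=\frac{\theta u}{(u-c)^2}+O\Big(\frac{|u|}{|u-c|^3}\Big).$$

We have $g(c)=c^2+O(1+|c|)$, and (1.2) gives $\sum p(c)\,c^2(u-c)^{-2}=1-f-uf'$. Hence

$$\mathcal Lq=\theta u(1-f-uf')+O\Big(\sum p(c)\frac{1+|c|}{|u-c|}\Big).$$

By the Cauchy–Schwarz inequality and (4.3), the error is $O(|u|^{-3/8}(1+V))$. Adding $\theta uq'$, we get

$$\mathcal Lq+\theta uq'=\theta u\big[1-f+\log f-(f-1)\,u(\log f)'\big]+O\big(|u|^{-3/8}(1+V)\big).$$

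The bracket is $O(|u|^{-3/2}V^2)$ by (4.2). So the whole expression is $O(|u|^{-3/8}(1+V^2))$.

Now put $u_k=\zeta Rr_k/r_m$. Then $u_{k+1}-u_k=\theta u_k/r_k$ and $|u_k|\le Cr_k$. By Taylor's formula and (4.2), the conditional mean of $q_{k+1}(u_{k+1})-q_k(u_k)$ given $\gamma^{(k)}$ equals

$$r_k^{-1}(\mathcal Lq_k+\theta uq_k')(u_{k+1})+O(r_k^{-2}|u_k|^{1/4}V)=O\big(r_k^{-1}|u_k|^{-3/8}(1+V^2)\big).$$

The centered increment is $O(1/|u_k|)$. By (4.3), its conditional variance is $O(r_k^{-1}|u_k|^{-3/4}(1+V))$.

For every $\varepsilon>0$ we have $\sum_{k\ge m}r_k^{-1}|u_k|^{-\varepsilon}\le C_\varepsilon R^{-\varepsilon}$. All moments of $V$ are bounded by Proposition 1.1. The first claim now follows from Minkowski's inequality for the conditional means and the Burkholder–Rosenthal inequality for the martingale part.

For the second claim, take the least $m$ with $R_m:=Rr_m/r_n\ge1$. Then $R_m$ is bounded and $|q_m(\zeta R_m)|\le CV$. Apply the first claim. ∎

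For any configuration, let $X^R$ be its set of defects divided by $R$:

$$X^R=\{\ell_i/R:\ell_i>0\}\cup\{h_j/R:h_j<0\}.$$

We use the vague topology on $\mathbb R\setminus\{0\}$.

**Theorem 4.2.** *Under $P^{\rm gamma}$, the configuration $X^R$ converges in law as $R\to\infty$. The limit $P^{\rm tail}$ is invariant under dilations. Its intensity is $\kappa\,dy/(\theta y)$ for $y>0$ and $\kappa\,dy/|y|$ for $y<0$.*

*Comment.* For θ = 1, [BO1, Proposition 6.3] identifies $P^{\rm tail}$ with the tail kernel process, in the coordinates $y=\pm e^s$. In this case

$$\kappa=\frac{(z-z')\sin\pi z\,\sin\pi z'}{\pi\sin\pi(z-z')},$$

which agrees with formula (6.1) of [BO1].

*Proof.* Fix $R\ge R_0>1$ and let $m,n\to\infty$ with $r_n/r_m\to R/R_0$. Apply Corollary 3.2 and Proposition 4.1. Under $P^{\rm gamma}$, the joint law of finitely many values $q(R\zeta)$ is then within $CR_0^{-3/8}$ of that of the values $q(R_0\zeta)$, in the $L^1$ Wasserstein distance. So these laws converge as $R\to\infty$, together with their means.

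The function $-q(R\,\cdot)$ is a Nevanlinna function. By (4.1), its representing measure is $|y|\nu^R(dy)$, where $\nu^R$ is the image of ν under $x\mapsto x/R$. Convergence of Nevanlinna functions implies vague convergence of their representing measures. Away from 0, the measure $\nu^R$ is asymptotically $\theta X^R$ on the right and $X^R$ on the left. Thus $X^R$ converges, and the limit is necessarily dilation invariant.

Finally, $q=u(f-1)+O(|u|^{-1/2}V^2)$ by (4.2). So (3.1) gives, for $u=R\zeta$,

$$-\langle\operatorname{Im}q(u)\rangle=\int_\Lambda\frac{\operatorname{Im}u}{|u-x|^2}\,\frac{\kappa x^2\,dx}{g(x)}+o(1)\longrightarrow\pi\kappa .$$

Hence the limit of $|y|\nu^R(dy)$ has mean $\kappa\,dy$. ∎

## 5. The factorization property

Call a sequence of functions $\Phi_n$ on partitions of $n$ *macroscopic* if

$$|\Phi_n|\le C,\qquad|\Phi_n(\lambda)-\Phi_n(\mu)|\le C\,|\lambda\triangle\mu|/n .$$

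We write $M^{(n)}_\tau[\,\cdot\,]$ for expectation under the z-measure.

**Theorem 5.1.** *Let $n\to\infty$ with τ bounded, and let $1\ll R_1\ll\dots\ll R_k\ll n$. Let $F$ be as in Corollary 3.2, let $F_1,\dots,F_k$ be bounded and continuous, and let $\Phi_n$ be macroscopic. Then*

$$M^{(n)}_\tau\Big[F\cdot\prod_iF_i(X^{R_i})\cdot\Phi_n\Big]-\langle F\rangle\prod_iP^{\rm tail}[F_i]\cdot M^{(n)}_\tau[\Phi_n]\longrightarrow0 .$$

We first examine the largest scale. Let $\sigma_n$ be the image of the measure $r_n^{-1}|x|\nu(dx)$ of $\gamma^{(n)}$ under $x\mapsto x/r_n$. These measures have uniformly bounded supports and total mass $1+O(1/n)$, and

$$q_n(\zeta r_n)=\tau+\int\frac{\sigma_n(dy)}{\zeta-y}.$$

Up to $o(1)$, a row of length $\alpha n$ contributes mass α at the point $\alpha/\theta$. A column of length $\alpha n$ contributes mass α at the point $-\alpha$.

**Lemma 5.2.** *Let $m\to\infty$ and $n\ge m$. If $\lambda,\tilde\lambda$ are two conditionally independent continuations of $\gamma^{(m)}$ to $n$ boxes, then $|\lambda\triangle\tilde\lambda|/n\to0$ in probability.*

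*Proof.* By Proposition 4.1 with $R=r_m$, we have $\sigma_n-\sigma_m\to0$ weakly in probability. So the length of any fixed row or column, divided by $n$, is determined by $\gamma^{(m)}$ up to $o(1)$. Also, for fixed $\varepsilon\in(0,1)$ and large $n$,

$$\mathbb E\,\sigma_n([-\varepsilon,\varepsilon])\le2\varepsilon\,\mathbb E|q_n(i\varepsilon r_n)|\le C\varepsilon .$$

Thus, with probability close to 1, a bounded number of rows and columns contain all but a small fraction of the boxes. ∎

*Proof of Theorem 5.1.* Adding a constant, we may regard $\Phi_n$ as a density bounded below. By the argument with Nevanlinna functions in Theorem 4.2, it suffices to replace each $F_i(X^{R_i})$ by a bounded Lipschitz function of finitely many values $q_n(R_i\zeta)$.

Fix a large $R_0$. Choose $m_i\sim nR_0/R_i$, and then $m_0\to\infty$ slowly, so that

$$m_0\ll m_k\ll\dots\ll m_1\ll n .$$

By Proposition 4.1, replacing $q_n(R_i\zeta)$ by $q_{m_i}(R_0\zeta)$ costs $O(R_0^{-3/8})+o(1)$. By Lemma 5.2, replacing $\Phi_n$ by $\mathbb E[\Phi_n\mid\gamma^{(m_0)}]$ costs $o(1)$.

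The factors now depend on the states with $n,m_1,\dots,m_k,m_0$ boxes respectively. Apply the Markov property and Corollary 3.2 to remove them one at a time, starting with $F$. Then let $R_0\to\infty$. ∎

**Lemma 5.3.** *For every ε > 0, the probability $M^{(n)}_\tau\{\max(\lambda_1,\lambda_1')\le\varepsilon n\}$ is bounded below for large $n$, uniformly over bounded τ.*

*Proof.* Start the process from the rectangle with $k$ rows and $l\ge k$ columns, and put $m=kl$. For this diagram, $V$ is bounded in terms of $k$ alone, and $\sigma_m$ is supported by $|y|\le C/k$. Proposition 4.1 with $\zeta=i$ and $R=r_m$ gives

$$\mathbb E\int\frac{y^2}{1+y^2}\,\sigma_n(dy)\le Ck^{-2}+C_k\,l^{-3/8}\qquad(n\ge m).$$

If $\max(\lambda_1,\lambda_1')>\varepsilon n$ and $n$ is large, this integral is at least $c_0\varepsilon^3$. Choose $k$ and then $l$ so large that this event has probability at most 1/2. The process started from $(\tau,\varnothing)$ passes through the rectangle with probability bounded below. ∎

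## 6. Universality

Consider the ensemble (0.1) on the configurations

$$\ell_i=\tau_N+\lambda_i-\theta(i-1),\qquad\lambda_1\ge\dots\ge\lambda_N,\quad\lambda_i\in\mathbb Z .$$

Here $\tau_N\in\Lambda$, and $\omega_N\ge0$ is any weight for which the total mass is finite. As before, $O$ is the union of the intervals $[\ell_i-\theta,\ell_i]$, and the holes are the unit intervals that fill its complement. Define the *height function*

$$H(x)=\int_x^\infty\rho_N,\qquad\rho_N=\mathbf 1_O-\mathbf 1_{[-\theta N,0]} .$$

Let $L=L_N\to\infty$ with $L\le\theta N/2$. We use two conditions.

**(W)** For $|x|\le L$ the weight is positive, and for some constants $\xi_N>0$,

$$\frac{\omega_N(x+1)}{\omega_N(x)}=\xi_N\,\frac{g(x)}{(x+\theta N)^2}\,e^{O(1/L)} .$$

**(T)** The following random variables are tight:

$$B_N=\inf_{h\in\mathbb R}\int_{\mathbb R}|H(x)-h|\,\frac{L^2\,dx}{(L+|x|)^3}.$$

Finally, put $n_N=\int_{|x|\le L/4}|x\,\rho_N(x)|\,dx$.

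**Theorem 6.1.** *Let θ > 0 be arbitrary.*

(i) *If* (W) *and* (T) *hold and $n_N\to\infty$ in probability, then $\{\ell_i\}$ converges in law to $P^{\rm gamma}$.*

(ii) *If, in addition, $R\to\infty$ and $n_N/R\to\infty$ in probability, then the pair $(\{\ell_i\},X^R)$ converges in law to $P^{\rm gamma}\otimes P^{\rm tail}$.*

(iii) *Conversely, suppose that $\omega_N(x+1)/\omega_N(x)\sim\mathrm{const}_N\cdot g(x)$ uniformly on bounded sets, and that $\{\ell_i\}$ converges in law to $P^{\rm gamma}$. Then the hypotheses of* (i) *hold for some $L\to\infty$.*

*Comments.* 1. The constants $\xi_N$ are arbitrary, and $L$ may grow arbitrarily slowly. Outside the window the ensemble is restricted only by (T).

2\. The conjecture needs a hypothesis beyond the jump of the macroscopic density. Restrict the z-measure $M_{z,z',\xi}$ of [BO1], with a fixed ξ < 1, to diagrams with at most $N$ rows. This ensemble has a junction and satisfies (W) and (T). But $n_N$ is tight, and the limit has only finitely many defects.

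*Proof of (i) and (ii).* (a) *Choosing two walls.* Fix δ > 0, and choose $K$ such that $B_N\le K$ with probability at least $1-\delta$. On this event there is an $h$ for which the integral in (T) is at most $2K$. In particular $\int_{-L}^L|H-h|\le16KL$.

The function $H$ is nondecreasing on $[-L,0]$ and nonincreasing on $[0,L]$. Hence $|H-h|\le C$ on the zone $L/8\le|x|\le L/2$, and this zone contains a bounded number of defects.

By the pigeonhole principle, there are $\varepsilon=\varepsilon(\delta)\in(0,1/20)$ and a nonrandom $L'\in[0.3L,0.4L]$ such that the event

$$\mathcal E=\big\{B_N\le K,\ \ \rho_N(x)=0\text{ whenever }\big||x|-L'\big|\le\varepsilon L\big\}$$

has probability at least $1-2\delta$. On $\mathcal E$ we have

$$\Big|\int_{-L'}^{L'}\rho_N\Big|\le C,\qquad\int_{-L'}^{L'}|x\rho_N|\le CL.\tag{6.1}$$

Put

$$J(c)=\int_{|x|>L'+\varepsilon L}\frac{\rho_N(x)\,dx}{c-x}.$$

Integrating by parts with $\rho_N=-(H-h)'$, we find that on $\mathcal E$

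$$|J'(c)|\le C/L^2\qquad\text{for }|c|\le L'+\varepsilon L/2.\tag{6.2}$$

(b) *Conditioning.* Call the particles in $(-L',L']$ inner and the others outer. Let $k$ be the number of inner particles and $y$ the largest particle not exceeding $-L'$. Put $\tau=y+k\theta$.

The inner particles are the first $k$ particles of a shifted diagram $(\tau,\mu)$. On $\mathcal E$, the function ρ of this diagram is $\rho_N\mathbf 1_{[-L',L']}$. By (1.1) and (6.1), on $\mathcal E$ we have

$$|\tau|\le C,\qquad|\mu|\le CL,\qquad\theta|\mu|\ge n_N-C.$$

Condition on the outer particles and on $n=|\mu|$. We consider only conditionings that are compatible with $\mathcal E$. The bounds on τ, $n$ and $J$ involve only the conditioning, so they hold for all of these. The diagram μ then ranges over the partitions of $n$ in the rectangle $\mu'_1\le k$, $\tau+\mu_1\le L'$.

Compare (0.1) with (1.3). The conditional weight of μ is proportional to $W(\mu)\prod_{\square\in\mu}g(c)e^{\phi(c)}$, where

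$$e^{\phi(c)}=\frac{\omega_N(c+1)}{\omega_N(c)\,g(c)}\,(c-y)(c-y+1-\theta)\prod_{\ell\text{ outer}}\frac{(c-\ell+\theta)(c-\ell+1)}{(c-\ell)(c-\ell+1-\theta)} .$$

Since $\frac{c-\ell+\theta}{c-\ell}=\exp\int_{\ell-\theta}^{\ell}\frac{dx}{c-x}$, we have

$$\prod_{\ell\text{ outer}}\frac{c-\ell+\theta}{c-\ell}=\frac{c+\theta N}{c-y}\,e^{J(c)} .$$

The same identity holds with $c+1-\theta$ in place of $c$. So (W) and (6.2) give

$$\phi(c)=\log\xi_N+2J(0)+O(1/L).\tag{6.3}$$

The constant term has no effect, because $n$ is fixed. The conditional law of μ is therefore $M^{(n)}_\tau$, restricted to the rectangle and reweighted by

$$\exp\sum_{\square\in\mu}\phi_0(c),\qquad|\phi_0|\le C/L .$$

We extend $\phi_0$ by zero to the remaining contents.

(c) *Applying the factorization property.* Put

$$\chi(\mu)=\min\Big\{1,\ \frac{2(L'-\tau-\mu_1)_+}{\varepsilon L},\ \frac{2\theta(k-\mu'_1)_+}{\varepsilon L}\Big\},\qquad\Phi_n=\chi\cdot\exp\sum_{\square\in\mu}\phi_0(c).$$

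The function χ vanishes outside the rectangle. It equals 1 on $\mathcal E$, and also whenever $\max(\mu_1,\mu'_1)\le c_0L$. Since $n\le CL$, the sequence $\Phi_n$ is macroscopic. By Lemma 5.3, the normalizing constant $Z$ of the conditional law satisfies

$$Z\ge M^{(n)}_\tau[\Phi_n]\ge c_0 .$$

Let $F$ and $F_1$ be bounded continuous functions of $\{\ell_i\}$ and of $X^R$ respectively, each depending on a compact window. For (i), take $F_1=1$ and $R=1$. With probability tending to 1 on $\mathcal E$, we have $R\ll n\le CL$. So the values of $F$ and $F_1$ can be read from $(\tau,\mu)$.

Theorem 5.1 holds along arbitrary sequences. Hence, uniformly over these conditionings,

$$\mathbb E[FF_1\chi\mid\cdot\,]=Z^{-1}M^{(n)}_\tau[FF_1\Phi_n]=\langle F\rangle\,P^{\rm tail}[F_1]\;\mathbb E[\chi\mid\cdot\,]+o(1).$$

Average over the conditioning. Since χ = 1 on $\mathcal E$, we obtain

$$\mathbb E[FF_1]=\langle F\rangle P^{\rm tail}[F_1]+O(\delta)+o(1).$$

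As δ is arbitrary, (i) and (ii) follow. ∎

*Proof of (iii).* Condition (W) holds whenever $L$ grows slowly enough.

By Proposition 4.1, $\langle|q(iR)|\rangle\le C$ for $R\ge1$. The imaginary part of $q(iR)$ then gives $\langle\nu(R\le|x|\le2R)\rangle\le C$. Its real part is $\int R^2(R^2+x^2)^{-1}\rho\,dx$, which gives $\langle|\int_{-R}^R\rho|\rangle\le C$. Consequently

$$\Big\langle\Big|\int_x^L\rho\Big|\Big\rangle\le C\big(1+\big|\log(|x|/L)\big|\big).$$

So the integral in (T), taken with $h=H(L)$, has expectation under $P^{\rm gamma}$ bounded uniformly in $L$. For fixed $L$ this integral is a bounded continuous function of the configuration, because $|H(x)-H(L)|\le|x-L|$. Thus (T) holds if $L$ grows slowly enough.

By Theorem 5.1, the dilations of the gamma process at $k$ widely separated scales are asymptotically independent copies of the tail process. The latter is nonempty with positive probability. Letting $k\to\infty$ shows that the gamma process has infinitely many defects almost surely. Hence $n_N\to\infty$ in probability if $L$ grows slowly enough. ∎

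**Corollary 6.2.** *Suppose that $\tau_N=0$, that* (W) *holds with $\xi_N=1$, and that $L^{-1}\sum|\lambda_i|$ is tight. Then $(\{\ell_i\},X^R)$ converges to $P^{\rm gamma}\otimes P^{\rm tail}$ whenever $1\ll R\ll L$.*

*Proof.* We have $\int|H|\le\theta\sum|\lambda_i|$, so (T) holds with $h=0$. Include the condition $\int|H|\le KL$ in the event $\mathcal E$. Integration by parts then gives $J(0)=O(1/L)$, and (6.3) becomes $\phi=O(1/L)$.

Condition on the outer particles only. For $n\le c_0L$, every partition of $n$ fits in the rectangle. So the conditional weight of $\{|\mu|=n\}$ is comparable to $(t)_n/n!$, where $t=g(\tau)/\theta$ is bounded above and below. It follows that $|\mu|\le\delta'L$ has conditional probability at most $C\delta'^{\,t}+o(1)$.

Thus $|\mu|/R\to\infty$ in probability on $\mathcal E$. This is the only use made of $n_N$ in the proof above. ∎

## 7. Confining potentials and zw-measures

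In this section $\tau_N=0$, and the hypotheses involve only the weight.

**Theorem 7.1.** *Let $\omega_N$ vanish to the left of $-\theta(N-1)$ and satisfy, elsewhere,*

$$\frac{\omega_N(x+1)}{\omega_N(x)}=\frac{g(x)\,e^{-U_N(x)}}{(x+\theta N)(x+\theta N+1-\theta)} .$$

*Suppose that, for some $L\to\infty$ with $L\le\theta N/2$,*

$$0\le U_N(x)\le C/L\quad(|x|\le L),\qquad U_N(x)\ge c_0/L\quad(|x|>L).$$

*Then $(\{\ell_i\},X^R)$ converges to $P^{\rm gamma}\otimes P^{\rm tail}$ whenever $1\ll R\ll L$.*

*Comment.* No regularity of $U_N$ is required. For example, take $U_N(x)=U(x/N)$, where $U(y)\asymp|y|^\alpha$ near 0 for some α > 0, and $U$ is bounded away from zero outside each neighborhood of 0. This corresponds to a macroscopic potential with derivative $U$. The theorem applies with $L=N^{\alpha/(\alpha+1)}$.

*Proof.* By (1.3), the ensemble is the measure proportional to $W(\lambda)\prod g(c)e^{-U_N(c)}$ on diagrams with at most $N$ rows. By Corollary 6.2, it suffices to show that $|\lambda|/L$ is tight. The diagrams with at most $c_0L$ boxes have total weight at least a constant times $L^t$.

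Let $|\lambda|=n\ge KL$ with $K$ large, and let $n'$ be the number of boxes with $|c|>L$. If $n'\ge n/2$, then $\prod e^{-U_N(c)}\le e^{-c_0n/(2L)}$.

Suppose instead that $n'<n/2$. Adding the boxes one at a time shows that $\int(|x|-2L)_+\,\nu(dx)\le\theta n'$. Together with (1.1), this gives $\int_{|x|\le8L}|x|\,\nu(dx)\ge\theta n/3$. By (4.1), $|q(iL)|\ge c_0n/L$. By Proposition 4.1, this event has $M_0^{(n)}$-probability at most $C_d(L/n)^d$, for every $d\ge2$.

The total weight of the diagrams with $n$ boxes is therefore at most $C_d\,n^{t-1}(L/n)^d$. Take $d>t$ and sum over $n\ge KL$. The result is $O(K^{t-d}L^t)$, which proves tightness. ∎

The *zw-measures* are the ensembles (0.1) with

$$\omega_N(x)^{-1}=\Gamma(z-x+1)\,\Gamma(z'-x+1)\,\Gamma(w+\theta(N-1)+x+1)\,\Gamma(w'+\theta(N-1)+x+1),$$

where $(z,z')$ and $(w,w')$ are admissible and $z+z'+w+w'>-1$. For θ = 1 they are the measures of [BO1, §7].

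**Theorem 7.2.** *For the zw-measures with any θ > 0, and for $1\ll R\ll N$, the pair $(\{\ell_i\},X^R)$ converges to the product of the gamma and tail processes with parameters $(-z,-z')$.*

*Proof.* Condition (W) holds with $L=\theta N/2$, $\xi_N=1$ and $g(x)=(x-z)(x-z')$. For the tightness required in Corollary 6.2 we use two published results.

First, the zw-measures for $N=1,2,\dots$ are consistent with the branching rule for the normalized Jack polynomials $P_\lambda(u_1,\dots,u_N)/P_\lambda(1,\dots,1)$ [O1]. They are therefore the marginals of a random sequence of signatures $\lambda(N)$. Along this sequence the normalized polynomials, restricted to a fixed finite-dimensional torus, form a bounded reversed martingale. So they converge uniformly on each such torus, almost surely.

Second, by [OO, Theorem 1.1], this convergence implies that $N^{-1}\sum_i|\lambda_i(N)|$ has a finite limit. ∎

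## 8. Changing the weight near the junction

Let θ be rational. Let $\tilde g$ be any positive function on Λ with $\tilde g(x)=x^2+sx+O(1)$, where $s\in\mathbb R$. There is a unique admissible pair, up to order, such that

$$z+z'=s,\qquad\sum_{x\in\Lambda}\log\frac{\tilde g(x)}{g(x)}=0.\tag{8.1}$$

Indeed, the terms of the sum are $O(x^{-2})$. As $zz'$ increases through its admissible range, the sum decreases continuously from $+\infty$ to $-\infty$.

**Theorem 8.1.** *Define $(z,z')$ by* (8.1).

(i) *Consider the measures proportional to $W(\lambda)\prod_{\square\in\lambda}\tilde g(c)$ on partitions of $n$, with τ = 0. For $1\ll R\ll n$, the configuration $X^R$ converges to $P^{\rm tail}$. The sequences $(\lambda_i/n)$ and $(\lambda'_j/n)$ have the same joint limit law as under the z-measures $M^{(n)}_0$.*

(ii) *Under the hypotheses of Theorem* 6.1(ii) *with $\tilde g$ in place of $g$, the configuration $X^R$ converges to $P^{\rm tail}$.*

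*In both cases the limit on the lattice scale is proportional to $e^AP^{\rm gamma}$, with the function $A$ defined in the proof.*

*Comment.* The limit law of the rows and columns under the z-measures exists by [KOO]. For θ = 1 it is the spectral measure of harmonic analysis on the infinite symmetric group, whose lifting is described by the Whittaker kernel. So that law is universal as well.

*Proof.* Put $\psi=\log(\tilde g/g)$, so that $|\psi|\le C/g$. Let $\gamma_0=(0,\varnothing)$.

Every $\gamma\in\mathcal X_K$ can be drawn as a down-set aligned with $\gamma_0$. The drawing is unique up to the translations $(i,j)\mapsto(i+kb,\,j+kb\theta)$, $k\in\mathbb Z$. Formulas (2.1) and (2.2) remain valid for such down-sets. Define

$$A(\gamma)=\sum_{\gamma\setminus\gamma_0}\psi(c)-\sum_{\gamma_0\setminus\gamma}\psi(c).$$

The translation with $k=1$ adds exactly one box of each content. By (8.1), $A$ does not depend on the drawing.

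This translation also increases $Y$ by the constant $b\theta$. So we may choose a drawing with $|Y(0)|\le b\theta$, and then $|A|\le C(1+V)$. If two elements of $\mathcal X_K$ agree on $[-R,R]$ with $R$ large, we align them there. Their values of $A$ then differ by $O(R^{-3/4})$. Thus $A$ is continuous on $\mathcal X_K$.

For a shifted diagram,

$$\prod_{\square\in\lambda}\frac{\tilde g(c)}{g(c)}=e^{A(\tau,\lambda)-A(\tau,\varnothing)} .$$

By Proposition 1.1, $e^A$ is uniformly integrable under the measures $M^{(n)}_\tau$. Hence Theorem 5.1 remains true with $Fe^A$ in place of $F$.

This proves (i), because bounded Lipschitz functions of finitely many $\lambda_i/n$ and $\lambda'_j/n$ are macroscopic. For (ii), repeat the proof of Theorem 6.1. The conditional law in step (b) acquires the factor $e^A$, and step (c) goes through with $Fe^A$ and $e^A$ in place of $F$ and 1. ∎
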